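# Minimum spanning trees of scale-free random graphs: distances are of order $\log^4 n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Put i.i.d. continuous costs on the edges of a Chung–Lu, Norros–Reittu or generalized random graph with degree exponent $\tau\in(2,3)$. We prove that the typical distance in the minimum spanning tree is asymptotic to an explicit constant times $(\log n)^4$, and that the diameter has the same order. For these models this settles the infinite-variance case of the strong-disorder optimal path problem of Braunstein, Buldyrev, Cohen, Havlin and Stanley. Their simulations had suggested $(\log n)^{\tau-1}$.

## 1. Introduction

### The problem and previous results

In the strong-disorder limit, the optimal path between two vertices of a network is the path joining them in the minimum spanning tree (MST). For random graphs with degree exponent $\tau$, Braunstein et al. [8] predicted that its length scales as $n^{1/3}$ for $\tau>4$ and as $n^{(\tau-3)/(\tau-1)}$ for $\tau\in(3,4)$. For $\tau\in(2,3)$ they proposed $(\log n)^{\tau-1}$ on numerical grounds, cautioning that this might be a crossover.

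The first two exponents have been established in several models.

- Addario-Berry, Broutin and Reed [1] proved that the MST of the complete graph has diameter of order $n^{1/3}$. Scaling limits were found in [2] and, for random cubic graphs, in [3].
- Safsafi [13] obtained the order $n^{1/3}$ for rank-one random graphs under moment conditions.
- Bhamidi and Sen [6] proved a scaling limit at scale $n^{(\tau-3)/(\tau-1)}$ for rank-one graphs with $\tau\in(3,4)$.

For $\tau\in(2,3)$, Bhamidi, Dhara and van der Hofstad [5] analysed percolation, and Gündlach and van der Hofstad [11] studied invasion percolation on power-law branching processes. I know of no earlier result determining the order of MST distances in this regime.

### The result

Fix $\tau\in(2,3)$ and $c_w>0$. Put $\alpha=1/(\tau-1)$ and $w_i=c_w(n/i)^\alpha$. Let $f:[0,\infty)\to[0,1]$ be concave with $f(y)\asymp y\wedge1$. The graph $G$ on $[n]$ contains each edge $ij$ independently with probability
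$$p_{ij}=f\Big(w_iw_j\Big/\sum_l w_l\Big).$$
Give its edges i.i.d. continuous costs. Let $T$ be the minimum spanning forest and $d_T$ its graph distance. Let $\sigma^2$ be the variance of the probability density on $\mathbb R$ proportional to $e^{z/2}f(e^{-\alpha z})$.

**Theorem.** *If $o,o'$ are independent uniform vertices of the largest component of $G$, then*
$$\frac{d_T(o,o')}{(\log n)^4}\longrightarrow\frac{(3-\tau)^4}{32\pi^2\sigma^2}\qquad\text{in probability.}$$
*Moreover, there are $c,C>0$ such that, with probability tending to one, the largest diameter of a component of $T$ lies between $c\log^4n$ and $C\log^4 n$.*

Differentiating the logarithm of the Mellin transform of $f$ twice gives the following values, where $\psi_1$ is the trigamma function.

| Model | $f(y)$ | $\sigma^2$ |
|---|---|---|
| Chung–Lu | $y\wedge1$ | $4+4(\tau-1)^2/(3-\tau)^2$ |
| Norros–Reittu | $1-e^{-y}$ | $4+(\tau-1)^2\psi_1((3-\tau)/2)$ |
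| Generalized random graph | $y/(1+y)$ | $\pi^2(\tau-1)^2/\sin^2(\pi(\tau-1)/2)$ |

The limit is small: about $5\cdot10^{-6}$ for Chung–Lu with $\tau=5/2$. The leading term is therefore invisible at simulated sizes. The theorem covers the models of [5]. It does not cover the Molloy–Reed construction simulated in [8].

### The idea

The key idea comes from [5]. At retention probabilities of order $n^{-(3-\tau)/2}$, connectivity is carried by hubs of many scales. They interact through a scale-invariant kernel of Durrett–Kesten type [10], and a tiny giant appears when the norm of that kernel passes 1.

We follow this giant through Kruskal's algorithm. On a logarithmic scale, the hubs not yet absorbed occupy an effective strip $[-R,R]$, where $R$ decreases from $\frac{3-\tau}2\log n$ to $O(1)$. The main new estimate is that the graph outside the giant is subcritical by $(1+o(1))\pi^2\sigma^2/(2R^3)$. Each unit decrease of $R$ then adds order $R^3$ to the depth of the tree, which produces the fourth power.

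Logarithmic strips were used for growing graphs in [7, 12]. The scales $R^{-2}$ and $R^3$ are familiar from fronts with a cutoff [4, 9]. Cutting Kruskal's algorithm into subcritical stages follows [1], and we use Sellke's threshold construction [14].

Constants $c,C$ depend only on $\tau,c_w,f$ unless indicated, and $n$ is always large. Unmarked norms are $L^2$ norms.

## 2. The kernel

Write $p_{ij}=p(i,j)$, where $p(u,v)=f((M/uv)^\alpha)$ for real $u,v>0$ and $M\asymp n^{3-\tau}$. Let $Z=\int e^{z/2}f(e^{-\alpha z})\,dz$, and let $z_0$ be the mean of the density $k_0(z)=Z^{-1}e^{z/2}f(e^{-\alpha z})$. Set
$$k(z)=k_0(z+z_0),\quad N=\sqrt{Me^{z_0}},\quad L=\log N,\quad t_*=\frac1{Z\sqrt M},\quad \beta=\alpha-\tfrac12,\quad a=\frac{\pi^2\sigma^2}8 .$$
Thus $k$ has mean $0$ and variance $\sigma^2$, $t_*\asymp1/N$, and $L\sim\frac{3-\tau}2\log n$.

The assumptions on $f$ give, with derivatives taken almost everywhere,
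$$p(u,v)\asymp1\wedge\Big(\frac{N^2}{uv}\Big)^\alpha,\quad 0\le-\frac{\partial\log p}{\partial\log u}\le\alpha,\quad k(z)\asymp e^{z/2}\wedge e^{-\beta z},\quad-\beta\le\frac{k'}k\le\frac12. \tag{1}$$
Also $-\partial\log p/\partial\log u\ge\alpha/2$ when $uv\ge C_0N^2$, for some constant $C_0$.

We regard a function of the label $u$ also as a function of $x=\log(u/N)$. With $y=\log(v/N)$,
$$t_*\sqrt{uv}\,p(u,v)=k(x+y).$$
Let $P$ be the operator with kernel $p$ on $L^2((0,\infty),du)$. Multiplication by $\sqrt u$ makes $t_*P$ unitarily equivalent to the self-adjoint operator
$$K\psi(x)=\int k(x+y)\psi(y)\,dy$$
on $L^2(\mathbb R)$, which has norm 1. (So $t_*=\|P\|^{-1}$. This value differs from the closed form for the threshold in the 2021 preprint of [5]. We use no result of that paper.)

For nonzero, compactly supported $Q:\mathbb R\to[0,1]$, put $\Lambda(Q)=\|Q^{1/2}KQ^{1/2}\|\le1$. By the Perron–Frobenius theorem for positive kernels, $K(Q\varphi)=\Lambda(Q)\varphi$ has a positive $L^2$ solution, unique up to scale. No other eigenvalue has a positive eigenfunction. By (1),
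$$-\beta\le\varphi'/\varphi\le1/2. \tag{2}$$

**Lemma 1.** *Let $R\to\infty$ and $Q=Q_R$. Suppose that, for every $\delta>0$, eventually $Q\le1/2$ on $(-\infty,-(1+\delta)R]$, and $\sup_{|x|\le(1-\delta)R}(1-Q)=o(R^{-2})$. Then*
$$\Lambda(Q)=1-(a+o(1))R^{-2}.$$
*If $\|\varphi\|=1$, then $\sqrt R\,\varphi(R\,\cdot)\to\Phi$ in $H^1(\mathbb R)$, where $\Phi(w)=\cos(\pi w/2)\mathbf 1_{|w|\le1}$.*

*Proof.* We have $\Lambda=\sup_\psi\langle\psi,K\psi\rangle/\int\psi^2/Q$. Take $\psi=R^{-1/2}U(\cdot/R)$, with $U\in C_c^\infty(-1,1)$ even and of norm 1. Then
$$\langle\psi,K\psi\rangle=\int k(z)\langle\psi,\psi(\cdot-z)\rangle\,dz=1-\frac{\sigma^2\|U'\|^2+o(1)}{2R^2}.$$
The infimum of $\|U'\|^2$ is $\pi^2/4$, so $\limsup R^2(1-\Lambda)\le a$.

Now take $\psi=Q\varphi/\|Q\varphi\|$, and write $\check\psi(x)=\psi(-x)$, so that $K\psi=k*\check\psi$. Let $\hat k$ be the characteristic function of $k$ and $\hat\psi$ the unitary Fourier transform. Since $\Lambda\int\psi^2/Q=\langle\psi,K\psi\rangle\le\int|\hat k||\hat\psi|^2$,
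$$\int(1-|\hat k|)|\hat\psi|^2+\Lambda\int_{Q\le1/2}\psi^2\le1-\Lambda. \tag{3}$$
Here $1-|\hat k(\xi)|\ge c(\xi^2\wedge1)$, and $1-|\hat k(\xi)|\sim\sigma^2\xi^2/2$ at zero. Hence $\|k*\check\psi-\check\psi\|\to0$. Also $\|K\psi-\psi\|\to0$, because $\langle\psi,K\psi\rangle\to1$. So $\|\psi-\check\psi\|\to0$, and (3) shows that the $L^2$ mass of $\psi$ outside $[-(1+\delta)R,(1+\delta)R]$ vanishes.

The functions $U_R=\sqrt R\,\psi(R\,\cdot)$ are thus tight in space and in frequency, hence precompact in $L^2$. Any limit $U$ is nonnegative, has norm 1 and is supported in $[-1,1]$. By (3) and Fatou's lemma, $\sigma^2\|U'\|^2/2\le a$. Wirtinger's inequality forces $U=\Phi$ and equality throughout. This gives the asymptotics of $\Lambda$, and also
$$R(1-|\hat k(\xi/R)|)^{1/2}\hat U_R(\xi)\to\tfrac{\sigma}{\sqrt2}|\xi|\hat\Phi(\xi)\quad\text{in }L^2.$$
Since $k'\in L^1$, we have $|\xi\hat k(\xi)|\le C(1-|\hat k(\xi)|)^{1/2}$. As $\varphi$ is proportional to $k*\check\psi$, convergence in $H^1$ follows. ∎

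## 3. The profile of the giant and the spectral gap

Set $\kappa=\min\{c_1/2,(1-\alpha)/8\}$, with $c_1$ from Lemma 2 below. For a large integer $b$ with $b^{-\kappa}\le1/4$, put
$$\omega(v)=(v\vee b)^{-\kappa},\qquad\chi=(1-\omega)\mathbf 1_{[1,n]},\qquad\rho(h)=1-e^{-h}.$$
The damping $\omega$ will absorb random fluctuations. For $t\in[0,1]$, let $h=h_t$ be the maximal nonnegative solution of
$$h(u)=t\int p(u,v)\chi(v)\rho(h(v))\,dv,\qquad u>0. \tag{4}$$
It is obtained by iteration from $+\infty$. It dominates every subsolution, increases with $t$, and is either zero or everywhere positive.

It is also continuous in $t$. Right-continuity holds because decreasing limits of solutions are solutions. For left-continuity, a nonzero $h_t$ is bounded above and away from zero on $[1,n]$. By strict concavity of $\rho$, for each $\theta\in(0,1)$ the function $\theta h_t$ is then a subsolution at some earlier time.

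Define $m=m(t)$ by $h_t(m)=1$, whenever this has a solution $m\ge2$.

**Lemma 2.** *Suppose $h\ne0$.*

*(a) For $u\ge1$, $c_1\le-uh'(u)/h(u)\le\alpha$, where $c_1>0$ does not depend on $b$ or $\kappa$.*

*(b) If $m\ge2$, then $m\le Cn$ and $I:=\int v^{-\alpha}\chi\rho(h)\,dv\ge cm^{1-\alpha}$. For each $A\ge1$,*
$$h(u)\asymp_A t(N^2/u)^\alpha I\qquad\text{for }u\ge N^2/(Am).$$

*Proof.* (a) The upper bound follows from (1). It implies that $v^\alpha\rho(h(v))$ is nondecreasing. Let $v_0=C_0N^2/u\le n/2$. If $v_0>1$, the range $v<v_0$ contributes at most $v_0\rho(h(v_0))/(1-\alpha)$ to the integral in (4), while $[v_0,2v_0]$ contributes at least $cv_0\rho(h(v_0))$. So in all cases a fixed fraction of the integral comes from $v\ge v_0$, where $-\partial\log p/\partial\log u\ge\alpha/2$.

(b) The bound $h(u)\le C(N^2/u)^\alpha n^{1-\alpha}\le C(n/u)^\alpha$ gives $m\le Cn$. Put $m'=m\wedge n$. The range $[m'/2,m']$ contributes order $m^{1-\alpha}$ to $I$, and $v<m'/2$ contributes $O(m^{1-\alpha})$. For $v\ge m'/2$ we have $p(u,v)\asymp_A(N^2/uv)^\alpha$, and the upper bound holds for all $v$. ∎

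For small $c$, the function $\mathbf 1_{[cn,2cn]}$ is a subsolution at $t=1$: on its support, the right side of (4) has order $c^{1-2\alpha}$. Hence $m(1)\ge cn$. By continuity there is a time $t_0$ with $m(t_0)=\sqrt b$.

For $t\ge t_0$ define
$$\lambda=1+\varepsilon=t/t_*,\qquad R=\log(N/m),$$
$$q=q_t=\min\{1,e^{-h}+\omega\}\,\mathbf 1\{1\le u\le n,\ h\le4\log n\},\qquad\gamma=1-\lambda\Lambda(q).$$
The function $q$ will bound the density of vertices outside the giant. On $[1,n]$ we have $|q-e^{-h}|\le\omega$. Lemma 2(a) gives
$$h(u)\ge(m/u)^{c_1}\quad(1\le u\le m),\qquad h(u)\le(m/u)^{c_1}\quad(u\ge m). \tag{5}$$
In particular $h_{t_0}\le\omega$ on $[b,n]$, so
$$q_{t_0}=1\quad\text{on }[b,n]. \tag{6}$$

Put $g=\sqrt u\,h$ and $r=\rho(h)/h$. In the variable $x$, equation (4) reads $g=\lambda K(\chi rg)$. Therefore $\lambda=1/\Lambda(\chi r)\ge1$. Let $\varphi$ be the positive eigenfunction for $Q=q$. Both $g$ and $\varphi$ satisfy (2).

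**Lemma 3.** *The following hold uniformly in $b$ and in $t\ge t_0$ with $R\ge1$.*

*(a) As $R\to\infty$, Lemma 1 applies to both $\chi r$ and $q$. In particular $\varepsilon R^2\to a$.*

*(b) For every $\eta>0$, $\psi\in\{g,\varphi\}$ and $|x|\le R$,*
$$|\log(\psi(x)/\psi(-R))|\le\eta(x+R)+C_\eta.$$

*(c) For $x\ge R$, $g(x)\asymp e^{-\beta(x-R)}g(R)$. For $x\le-R$, $g(x)\le Ce^{\beta(x+R)}g(-R)$.*

*Proof.* (a) By (5), both weights are at most $1/2$ for $x\le-R-C$. Both are at least $1-2e^{-\kappa(x+R)}$ on $[-R,\log(n/N)]$, which contains $[-R,R]$.

(b) By (2), it suffices to show that $\psi(x+1)/\psi(x)\to1$ along any sequence with $R-|x|\to\infty$. Again by (2), a subsequence of $\psi(x+\cdot)/\psi(x)$ converges locally uniformly to a positive continuous $\psi_\infty$.

We have $\psi\ge K(QK(Q\psi))$, and $Q\to1$ locally uniformly around both $x$ and $-x$. Fatou's lemma gives $\psi_\infty\ge(k*\check k)*\psi_\infty$. The random walk with step density $k*\check k$ is symmetric with finite variance, hence recurrent. So the positive superharmonic function $\psi_\infty$ is constant.

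(c) The first claim is Lemma 2(b). For the second, split $g(x)=\lambda\int k(x+y)(\chi rg)(y)\,dy$ at $y=R$. For $y\le R$ we have $k(x+y)\le Ce^{(x+R)/2}k(y-R)$, so that part is at most $Ce^{(x+R)/2}g(-R)$. The other part is at most
$$C\lambda g(R)e^{\beta(x+R)}\int k(z)e^{-\beta z}\,dz.$$
The integral is finite because $0<\beta<1/2$. Finally, the range $y\in[R-1,R]$ shows that $g(-R)\ge c\lambda g(R)$. ∎

In $\lambda\Lambda(q)$ the terms of order $R^{-2}$ cancel. We find the next term by a commutator identity of Pohozaev type.

**Proposition 4.** *Along any sequence with $t\ge t_0$, $R\to\infty$ and $b\to\infty$, we have $\gamma R^3\to4a$.*

*Proof.* Multiply $g$ and $\varphi$ by constants so that $\|g\|=\|\varphi\|=1$. Put $A=\chi rg$, $B=q\varphi$ and $\mu=1-\gamma$. Then
$$g=\lambda KA,\qquad\mu\varphi=\lambda KB. \tag{7}$$
By Lemma 3(a), $\lambda,\mu\to1$, $\langle A,\varphi\rangle\to1$ and $\|g'\|=O(1/R)$. By (2), $g$ and $\varphi$ are uniformly bounded.

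Let $\mathcal I=[-L,\log(n/N)]$, which corresponds to the labels $[1,n]$. Define
$$V=\int_{\mathcal I}(r-e^{-h})\varphi g\,dx,\qquad\mathcal E=\int_{\mathcal I}\omega\varphi g\,dx+\sum_{x\in\partial\mathcal I}\varphi(x)A(x).$$
We have $0\le r-e^{-h}\le h\wedge1$, and $r-e^{-h}\ge c$ on $[-R,-R+1]$. Hence $V\ge c\varphi(-R)g(-R)$.

*Step 1: $\mathcal E=o(V)+O(e^{-cR})$.* For $x\le-R$, (2) and Lemma 3(c) give $\varphi g\le CV$. Together with Lemma 3(b), this gives $\varphi g\le Cu^{\kappa/2}V$ for $1\le u\le N$. These labels contribute at most
$$CV\int_1^\infty\omega(u)u^{\kappa/2}\,\frac{du}u\le Cb^{-\kappa/2}V.$$
Labels $u>N$ contribute at most $N^{-\kappa}\le e^{-\kappa R}$.

At the left endpoint, $A\le m^{-1/2}g(-R)$ and $\varphi\le m^\beta\varphi(-R)$. Their product is $o(V)$, since $m\ge\sqrt b$. At the right endpoint, $A=O(e^{-cR})$ by Lemma 3(c), because $\log(n/N)-R\ge\log(n/N^2)\ge cR$.

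*Step 2: relating $\gamma$ to $V$.* By (7) and symmetry, $\mu\langle A,\varphi\rangle=\langle g,B\rangle$. Thus $\gamma\langle A,\varphi\rangle=\int(\chi r-q)\varphi g=V+O(\mathcal E)$, and
$$\gamma=(1+o(1))V+O(e^{-cR}). \tag{8}$$

*Step 3: the commutator.* Fix a smooth odd nondecreasing function $s_0$ equal to 1 on $[1/2,\infty)$, and put $s(x)=s_0(x/R)$. The function $A$ has bounded variation, and $g'(x)=-\lambda\int k(x+y)\,dA(y)$. Hence
$$J:=-\lambda\iint B(x)(s(x)+s(y))k(x+y)\,dx\,dA(y)=\int sBg'\,dx-\mu\int s\varphi\,dA .$$
Since $A$ is a constant multiple of $\chi\sqrt u\,\rho(h)$,
$$dA=\chi\big[e^{-h}g'+\tfrac12(r-e^{-h})g\big]dy+rg\,d\chi. \tag{9}$$
Here $|g'|\le g/2$. The measure $d\chi$ has two endpoint atoms and a density bounded by $\omega$. Also $s=-1$ on $y\le-R/2$, while $h\le e^{-cR}$ elsewhere. So
$$\int s\varphi\,dA=\int sBg'\,dx-\frac V2+O(\mathcal E+e^{-cR}).$$
Using (8) and $|\int sBg'|\le\|g'\|=o(1)$, we obtain
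$$J=\gamma\int sBg'\,dx+\frac{\mu V}2+O(\mathcal E+e^{-cR})=\big(\tfrac12+o(1)\big)V+O(e^{-cR}). \tag{10}$$

*Step 4: evaluating $J$.* If $|x|\vee|y|>3R/4$ and $s(x)+s(y)\neq0$, then $|x+y|\ge R/4$. By the exponential tails of $k$, this region contributes $O(e^{-cR})$, atoms included. In the remaining region, $B=(1+O(e^{-cR}))\varphi$ and $dA=(g'+O(e^{-cR})g)\,dy$. We may therefore replace $B$ by $\varphi$ and $dA$ by $g'\,dy$ everywhere, at cost $O(e^{-cR})$.

Let $\Phi_R=\sqrt R\,\varphi(R\,\cdot)$ and $\Gamma_R=\sqrt R\,g(R\,\cdot)$. Both tend to $\Phi$ in $H^1$. Substituting $y=Rw$ and $z=x+y$ gives
$$R^3J=-\lambda\int\Gamma_R'(w)\Big[R^2\!\int k(z)\,\Phi_R\big(\tfrac zR-w\big)\big(s_0(w)-s_0(w-\tfrac zR)\big)dz\Big]dw+o(1).$$
Write $\Phi_R(z/R-w)$ as $\Phi_R(-w)$ plus its increment. Since $k$ has mean zero and variance $\sigma^2$, the bracket converges in $L^2$ to
$$-\tfrac12\sigma^2\Phi(-w)s_0''(w)+\sigma^2\Phi'(-w)s_0'(w).$$
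On the support of $s_0'$ we have $\Phi'^2-\Phi\Phi''=\pi^2/4$, and $\int s_0'=2$. Hence
$$R^3J\to\sigma^2\!\int s_0'\Phi'^2+\frac{\sigma^2}2\int s_0''\Phi\Phi'=\frac{\sigma^2}2\int s_0'(\Phi'^2-\Phi\Phi'')=2a.$$
Combine this with (8) and (10). ∎

**Lemma 5.** *Fix $R_1\ge1$. Uniformly over times with $R\le R_1$, and with constants depending on $R_1$, we have $\gamma\ge c$ and*
$$h(u)\asymp(m/u)^\alpha\quad(u\ge m),\qquad tN^{2\alpha}\asymp m^{2\alpha-1}. \tag{11}$$

*Proof.* Lemma 2(b) with $A=e^{2R_1}$ applies to all $u\ge m$. It gives the first relation, then $I\asymp m^{1-\alpha}$, and then the second relation. It also shows that, for $u\ge m$, a fixed fraction of the integral in (4) comes from $v\le m$.

On the support of $q$, (5) gives $v\ge m(\log n)^{-C}$, so $\omega\log n=o(1)$. Hence
$$qh\le\Big(\frac h{e^h-1}+o(1)\Big)\chi\rho(h).$$
The prefactor is at most $1+o(1)$ everywhere, and at most $0.6$ for $v\le m$.

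Let $\mathcal B\psi=tP(q\psi)$. It follows that $\mathcal Bh\le(1+o(1))h$ everywhere and $\mathcal Bh\le(1-c)h$ on $[m,\infty)$. So $q\,\mathcal Bh\le(1-c')\chi\rho(h)$ everywhere, and $\mathcal B^2h\le(1-c')h$. The operator $\mathcal B$ is self-adjoint on $L^2(q\,du)$ with norm $\lambda\Lambda(q)$. The Schur test finishes the proof. ∎

## 4. Comparison with the random graph

Let $X_{ij}$ be independent and uniform on $(0,1/p_{ij})$, and let $G_t=\{ij:X_{ij}\le t\}$. Then $G_1$ has the law of $G$, and its edge costs $X_{ij}$ are conditionally i.i.d. uniform.

Let $W=[b]$, and let $S(t)$ be the set of vertices connected to $W$ in $G_t$. Let $F$ be the forest produced by Kruskal's algorithm on $G_1$ when the vertices of $W$ are regarded as connected from the start. Then $F\subseteq T$. Each $v\in S(t)$ has a unique $F$-path to $W$, and this path lies in $G_t$. Call its length the *depth* $D(v)$.

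### Parameters and the time grid

Fix $\eta\in(0,1/20)$, and put $\gamma_*(\varepsilon)=4a^{-1/2}\varepsilon^{3/2}$. By Lemma 3(a) and Proposition 4, there are $R_1$ and $b_0$ such that, whenever $b\ge b_0$, $t\ge t_0$ and $R\ge R_1$,
$$0<\varepsilon\le\eta,\qquad\gamma\ge(1-\eta)\gamma_*(\varepsilon).$$
Fix a large $b\ge b_0$, and then fix $\delta\in(0,1/4)$. From now on, asymptotics are for fixed $\eta,b,\delta$. Constants written $c,C$ do not depend on these parameters.

Let $t_+$ be a time with $R=R_1$, and let $t_{(\delta)}$ be a time with $m=N^\delta$. By Lemma 3(a),
$$\varepsilon(t_0)\sim\frac a{L^2},\qquad\varepsilon(t_{(\delta)})\sim\frac a{(1-\delta)^2L^2}. \tag{12}$$

Construct a grid $t_0<t_1<\dots$ ending at 1. A subscript $\nu$ means evaluation at $t_\nu$.

- Before $t_+$, take steps $\Delta_\nu=\lambda_{\nu+1}-\lambda_\nu=\eta\gamma_*(\varepsilon_\nu)$.
- From $t_+$ on, take $t_{\nu+1}=(1+c_\eta)t_\nu$, where $2c_\eta$ is the lower bound on $\gamma$ in Lemma 5.

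Shorten steps as needed to include $t_{(\delta/2)}$, $t_{(\delta)}$, $t_+$ and 1. There are $O_\eta(L)$ steps, and
$$\lambda_{\nu+1}\Lambda(q_\nu)\le\begin{cases}1-(1-2\eta)\gamma_*(\varepsilon_\nu)\le1-3a/L^3,&t_\nu<t_+,\\ 1-c_\eta,&t_\nu\ge t_+.\end{cases} \tag{13}$$

**Lemma 6.** *With probability at least $1-C/b-o(1)$, the following hold at every grid time $t$ and for every $v\in[1,n]$:*

- *(G1) $S(t)$ contains every $j$ with $h_t(j)\ge2\log n$;*
- *(G2) $\#\{j\le v:j\in S(t)\}\ge\int_1^v\chi\rho(h_t)\,du$;*
- *(G3) $\#\{j\le v:j\notin S(t)\}\le\int_1^vq_t\,du$.*

*Proof.* The variables $-p_{ij}^{-1}\log(1-p_{ij}X_{ij})\ge X_{ij}$ are exponential with rates $p_{ij}$. Let $S'(t)\subseteq S(t)$ be the clusters of $W$ that they define. The three properties are increasing in the set, so it suffices to treat $S'$.

*Thresholds.* Explore $S'$ at the successive grid times. An undiscovered vertex $i$ has survived the total hazard $\sum_js_jp_{ij}$, where $j$ runs over discovered vertices and $s_j$ is the time up to which the edges of $j$ have been exposed. By lack of memory, the joint law of the sets is unchanged if $i$ is discovered when this hazard reaches $E_i$, where the $E_i$ are i.i.d. standard exponentials [14]. In this construction,
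$$S'(t)\supseteq W\cup\{i:E_i\le H(i)\},\qquad H(u):=t\sum_{j\in S'(t)}p(u,j).$$

With probability $1-o(1)$, we have $\max E_i\le2\log n$, and at least $cN$ vertices $j\le N^2$ satisfy $E_j\le t_*p_{1j}$. These vertices lie in $S'(t_0)$, so $H(1)\ge c_2$ at all grid times, for a constant $c_2\in(0,1)$. Thus $H$ and $h_t$ both belong to the class $\mathcal C$ of nonincreasing functions $\psi$ on $[1,n]$ with $u^\alpha\psi(u)$ nondecreasing and $\psi(1)\ge c_2$.

*A uniform law of large numbers.* With probability at least $1-C/b$, for every integer $v\in[b,n]$ and every $\psi\in\mathcal C$,
$$\#\{i\le v:E_i\le\psi(i)\}\ge(1-v^{-2\kappa})\Sigma,\qquad\Sigma:=\sum_{i\le v}\rho(\psi(i)). \tag{14}$$
To see this, note that the $\rho(E_i)$ are uniform. By Chernoff's bound, for an integer interval $Y\subseteq[v]$ and $s\in\{0,1/v,\dots,1\}$,
$$\#\{i\in Y:\rho(E_i)\le s\}\ge s|Y|-\sqrt{12s|Y|\log v}$$
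except with probability $v^{-6}$. Take a union bound over $v,Y,s$.

Now split $[v]$ into $\ell\le Cv^{3\kappa}\log v$ intervals whose endpoints have ratio at most $1+v^{-3\kappa}$. On each, round the minimum of $\rho(\psi)$ down to a multiple of $1/v$. The count in (14) is then at least
$$(1-v^{-3\kappa})\Sigma-\ell-\sqrt{12\ell\Sigma\log v}.$$
Since $\Sigma\ge cv^{1-\alpha}\ge cv^{8\kappa}$, this proves (14) for large $b$.

*Comparison.* Use (14) for $v\ge b$ and $W\subseteq S'$ for $v<b$. For all real $v\in[1,n]$ this gives
$$|S'(t)\cap[1,v]|\ge\int_1^v\chi\rho(H)\,du.$$
Since $p(u,\cdot)$ is nonincreasing, $H\ge tP(\chi\rho(H))$. Let $\theta=\min_{[1,n]}H/h>0$. If $\theta<1$, strict concavity gives $H\ge tP(\chi\rho(\theta h))>\theta h$ everywhere, a contradiction. So $H\ge h$, and (G1) and (G2) follow.

It suffices to check (G3) at integers $v\notin S'(t)$. For these, $v>b$ and $h(v)<2\log n$. Apply (14) to $h$, and use $\int_1^v\rho(h)\le Cv\rho(h(v))$:
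$$\#\{j\le v:j\notin S'(t)\}\le1+\int_1^ve^{-h}du+Cv^{1-2\kappa}\rho(h(v)).$$
On $[v/2,v]$ we have $h\le4\log n$, so $q\ge e^{-h}+v^{-\kappa}\rho(h(v))$ there. On all of $[1,n]$ we have $q\ge e^{-h}-n^{-4}$. Hence
$$\int_1^vq\,du\ge\int_1^ve^{-h}du-1+\tfrac12v^{1-\kappa}\rho(h(v)).$$
Since $\rho(h(v))\ge cv^{-\alpha}$, (G3) follows for large $b$. ∎

Call the event of Lemma 6 $\mathcal G$. Below, "w.h.p." means that the probability of failing on $\mathcal G$ is $o(1)$. When conditioning at a given time, we retain only the parts of $\mathcal G$ that are determined by then.

Let $\mathcal F_t$ be generated by $S(t)$ and by the edges of $G_t$ inside it, with their costs. It determines $D$ on $S(t)$ and all earlier clusters. Given $\mathcal F_t$, the variables $X_{ij}$ with an endpoint outside $S(t)$ are independent. Those with both endpoints outside have their original law, and the others are conditioned to exceed $t$.

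By (G3), $\sum_{j\notin S_\nu}\psi(j)\le\int q_\nu\psi\,du$ for every nonnegative nonincreasing $\psi$. Iterating gives
$$\sum_{j_1,\dots,j_l\notin S_\nu}p(i,j_1)\cdots p(j_{l-1},j_l)\psi(j_l)\le(Pq_\nu)^l\psi(i). \tag{15}$$
Consequently, summing over self-avoiding paths $j_0,\dots,j_l$ in $G_{t_{\nu+1}}\setminus S_\nu$,
$$\mathbb E\Big[\sum\psi(j_0)\psi(j_l)\,\Big|\,\mathcal F_{t_\nu}\Big]\le(\lambda_{\nu+1}\Lambda(q_\nu))^l\int_1^n\psi^2\,du. \tag{16}$$

Take $\psi=1$ and use (13). W.h.p., in every stage after $t_+$, all such paths have length $O_\eta(L)$. Therefore
$$\text{every vertex of }S(1)\text{ reaches }S(t_+)\text{ within }O_\eta(L^2)\text{ steps of its }F\text{-path}. \tag{17}$$
The same count applies to $G_1\setminus S(1)$, by Lemma 5. W.h.p. its paths have length $O_\eta(L)$, and its expected number of connected pairs is $O_\eta(n)$. By (G2), $|S(1)|\ge cn$.

## 5. Exponential moments of the depth

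Put $D_*=L^4/(32a)$.

**Lemma 7.** *Let $\theta=\vartheta/L^3$ with $|\vartheta|\le a$. Let $\psi\in L^2(0,\infty)$ be nonnegative and nonincreasing. Then*
$$\mathbb E\Big[\mathbf 1_{\mathcal G}\sum_{i\in S(t_+)}e^{\theta(D(i)-D_*)}\psi(i)\Big]\le N^{1/2+C(\eta+\vartheta^2)}\|\psi\|, \tag{18}$$
$$\mathbb E\Big[\mathbf 1_{\mathcal G}\sum_{i\in S(t_{(\delta)})}e^{\theta D(i)}\psi(i)\Big]\le N^{C\delta}\|\psi\|. \tag{19}$$

*Proof.* Add an initial stage with $t_{-1}=0$, $S_{-1}=W$ and $q_{-1}=q_{t_0}$. By (6), property (G3) holds for it. Write $Z_\nu(\psi)=\sum_{i\in S_\nu}e^{\theta D(i)}\psi(i)$.

The $F$-path of a vertex in $S_{\nu+1}\setminus S_\nu$ runs in $G_{t_{\nu+1}}\setminus S_\nu$ until it enters $S_\nu$ by an edge of cost in $(t_\nu,t_{\nu+1}]$. A given boundary edge $ij$ has such a cost with conditional probability at most $(t_{\nu+1}-t_\nu)p_{ij}/(1-t_\nu)$. Summing over self-avoiding paths and using (15),
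$$\mathbb E[Z_{\nu+1}(\psi)\mid\mathcal F_{t_\nu}]\le Z_\nu(\mathcal M_\nu\psi),\qquad\mathcal M_\nu=\mathrm{Id}+\frac{t_{\nu+1}-t_\nu}{1-t_\nu}\sum_{l\ge1}e^{\theta l}t_{\nu+1}^{l-1}(Pq_\nu)^l .$$
These operators are deterministic and preserve nonnegative nonincreasing functions. For such functions, $Z_{-1}(\psi)\le b\|\psi\|$. Hence
$$\mathbb E[\mathbf 1_{\mathcal G}Z_\nu(\psi)]\le b\|\psi\|\prod_{-1\le\nu'<\nu}\|\mathcal M_{\nu'}\|.$$

Since $(Kq)^l=Kq^{1/2}(q^{1/2}Kq^{1/2})^{l-1}q^{1/2}$, we have $\|(t_*Pq)^l\|\le\Lambda(q)^{l-1}$. This gives $\|\mathcal M_{-1}\|\le CL^3$. For $t_0\le t_\nu<t_+$, write $\gamma_*=\gamma_*(\varepsilon_\nu)$. By (13), $e^{-\theta}\ge1-\theta$ and $t_\nu=o(1)$,
$$\log\|\mathcal M_\nu\|\le\frac{\Delta_\nu}{(1-t_\nu)((1-2\eta)\gamma_*-\theta)}\le\Delta_\nu\Big(\frac{1+C(\eta+\vartheta^2)}{\gamma_*}+\frac\theta{\gamma_*^2}\Big).$$
In each step $\gamma_*$ changes by a factor $1+O(\eta)$. Comparing with integrals and using (12),
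$$\sum_{t_0\le t_\nu<t_+}\frac{\Delta_\nu}{\gamma_*}=(1+O(\eta))\frac L2,\qquad\sum_{t_0\le t_\nu<t_+}\frac{\Delta_\nu}{\gamma_*^2}=(1+O(\eta))D_* .$$
This proves (18). Between $t_0$ and $t_{(\delta)}$, the sum of the logarithms is at most $CL^3(\varepsilon(t_{(\delta)})-\varepsilon(t_0))\le C\delta L$, which proves (19). ∎

Next we remove the wiring of $W$.

**Lemma 8.** *W.h.p., $D\le C\delta L^4$ on $S(t_{(\delta)})$, and this set spans a subtree of $T$ of diameter at most $Cb\delta L^4$.*

*Proof.* Apply (19) with $\vartheta=a$ and $\psi=\mathbf 1_{(0,2N^{2\delta}]}$. By Markov's inequality, w.h.p. every vertex of $S(t_{(\delta)})$ with label at most $2N^{2\delta}$ has depth at most $C\delta L^4$.

Let $Q$ be the indicator of the labels $[N^{2\delta},n]$. Lemma 1 with $R=(1-2\delta)L$, together with (12), gives
$$\lambda(t_{(\delta)})\Lambda(Q)\le1-c\delta/L^2.$$
Counting as in (16), w.h.p. $G_{t_{(\delta)}}$ has no self-avoiding path of length $\lceil L^{7/2}\rceil$ on labels above $2N^{2\delta}$. This proves the depth bound.

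To connect $W$, we use two-step paths between hubs, as in [5]. By (G1) and (5), $S(t_{(\delta/2)})$ contains all labels up to $N^{\delta/4}$. It has at most $b$ components in $G_{t_{(\delta/2)}}$. So one component contains a set $Y$ of at least $N^{\delta/4}/(2b)$ such labels outside $W$.

By (12), $\Delta t:=t_{(\delta)}-t_{(\delta/2)}\ge c\delta/(NL^2)$. Given $G_{t_{(\delta/2)}}$, each edge $ij$ is in $G_{t_{(\delta)}}$ independently, with probability at least $p_{ij}\Delta t$. Fix $i\in W$. Each $j\in(N^2,2N^2]$ is independently adjacent to both $i$ and $Y$ with probability at least
$$c(\Delta t)^2b^{-\alpha}|Y|N^{-\alpha\delta/4}.$$
These probabilities sum to at least $c_{b,\delta}L^{-4}N^{(1-\alpha)\delta/4}\to\infty$.

So w.h.p. $S(t_{(\delta)})$ is a single component of $G_{t_{(\delta)}}$. On it, $T$ consists of $b$ trees of $F$ joined by $b-1$ edges. The diameter bound follows. ∎

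In particular, $S(1)$ is w.h.p. connected, and it is the largest component by the estimates following (17).

Now apply (18) with $\vartheta=a$ and $\psi=\mathbf 1_{(0,n]}$. W.h.p. $D\le CL^4$ on $S(t_+)$. Combining this with (17), Lemma 8 and the bound on paths outside $S(1)$, w.h.p.
$$\text{every component of }T\text{ has diameter at most }C(1+b\delta)L^4. \tag{20}$$

## 6. Typical distances

Let $o,o'$ now be independent and uniform on $[n]$. For $v\in S(1)$, let $\pi_t(v)$ be the first vertex of $S(t)$ on the $F$-path from $v$ to $W$.

### Where a path enters the giant

Fix a grid time $t\in[t_{(\delta)},1)$. For $j\notin S(t)$, let $X_j^*=\min_{i\in S(t)}X_{ij}$, attained at $i=I_j$. Let $\mathcal H_t$ be generated by $\mathcal F_t$, the $X_j^*$, and the $X_{jj'}$ with $j,j'\notin S(t)$.

Outside $S(t)$, the forest $F$ is the minimum spanning forest of $G_1$ with $S(t)$ contracted to a point. So $\mathcal H_t$ determines $S(1)$ and the components of $F\setminus S(t)$. Each such component inside $S(1)$ is attached to $S(t)$ by exactly one edge $jI_j$, and $\mathcal H_t$ determines $j$. Given $\mathcal H_t$, the $I_j$ are independent, and $\mathbb P(I_j=i\mid\mathcal H_t)$ is proportional to the hazard rate $p_{ij}/(1-X_j^*p_{ij})$.

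If $p_{1j}>1/2$, then $p_{ij}\ge i^{-\alpha}/2$ for all $i$. So w.h.p. every such $j>N^{\delta/4}$ has a neighbour in $G_{1/2}$ with label at most $N^{\delta/4}$. Consequently, w.h.p., at all the times considered, $X_j^*p_{1j}\le1/2$ whenever $X_j^*\le1$. At time $t$ this property is $\mathcal H_t$-measurable, and we work on it from now on. Since (G2) gives $t\sum_{i\in S(t)}p_{ij}\ge h_t(j)$, every attaching vertex $j$ satisfies
$$\mathbb P(I_j=i\mid\mathcal H_t)\le2tp_{ij}/h_t(j). \tag{21}$$

We need two bounds on this ratio. By (G1) and (5), every label outside $S(t)$ is at least $m(\log n)^{-C}$. For $t\ge t_+$, (11) therefore gives
$$tp_{ij}/h_t(j)\le N^{o(1)}m^{\alpha-1}i^{-\alpha}\qquad(i\ge1,\ j\notin S(t)). \tag{22}$$
At all the times considered,
$$tp_{ij}/h_t(j)\le N^{o(1)}(mi)^{-1/2}\qquad(i,j\notin S(t)). \tag{23}$$

For $t\ge t_+$, (23) follows from (22). For $t<t_+$, put $x=\log(i/N)$ and $y=\log(j/N)$. Both are at least $-R-o(L)$, and
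$$\sqrt i\,tp_{ij}/h_t(j)=\lambda k(x+y)/g(y).$$
Here $g=\sqrt u\,h$, so $g(-R)=\sqrt m$. Lemma 3(b,c) and (2) give $g(y)\ge N^{-o(1)}\sqrt m\,e^{-\beta(y-R)_+}$. By (1), $k(x+y)\le N^{o(1)}e^{-\beta(y-R)_+}$. This proves (23).

**Lemma 9.** *Given $\zeta>0$, if $\eta$ is small enough in terms of $\zeta$, then w.h.p. either $o\notin S(1)$ or $|D(o)-D_*|\le2\zeta L^4$.*

*Proof.* The expected number of edges of $G_{t_+}$ is $O(t_+n)=o(n)$, so w.h.p. $o\notin S(t_+)$. Let
$$Y=\{i\in S(t_+):|D(i)-D_*|>\zeta L^4\}.$$
By (17), it suffices to show that $\pi_{t_+}(o)\in Y$ has probability $o(1)$ on $\mathcal G$. By (21) and (22), with $m=Ne^{-R_1}$, this probability is at most
$$o(1)+N^{o(1)}\,\mathbb E\Big[\mathbf 1_{\mathcal G}\sum_{i\in Y}N^{\alpha-1}i^{-\alpha}\Big].$$

Labels $i\le N^{1-\eta}$ contribute at most $CN^{-\eta(1-\alpha)}$ to the sum. For the others, use $\psi(u)=N^{\alpha-1}(u\vee N^{1-\eta})^{-\alpha}$, which has $\|\psi\|\le CN^{-1/2+\eta}$. For $\vartheta\in(0,a]$,
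$$\mathbf 1_Y(i)\le N^{-\vartheta\zeta}\sum_\pm e^{\pm\vartheta(D(i)-D_*)/L^3}.$$
By (18), these labels contribute at most $CN^{-\vartheta\zeta+C(\eta+\vartheta^2)}$ in expectation. Choose $\vartheta$ and then $\eta$ so that the exponent is negative. ∎

**Lemma 10.** *W.h.p., $o$ and $o'$ do not lie in the same component of $F$ restricted to $S(1)\setminus S(t_{(\delta)})$.*

*Proof.* Let $\mathcal A_\nu$ be the event that they lie in the same component of $F$ restricted to $S(1)\setminus S_\nu$. This event is empty at the final grid time.

Suppose $t_\nu\ge t_{(\delta)}$ and $\mathcal A_\nu\setminus\mathcal A_{\nu+1}$ occurs. Then $\pi_{t_{\nu+1}}(o)$ and $\pi_{t_{\nu+1}}(o')$ are joined by an $F$-path, possibly of length zero, inside $S_{\nu+1}\setminus S_\nu$. Which pairs are so joined is determined by $\mathcal F_{t_{\nu+1}}$.

Given $\mathcal H_{t_{\nu+1}}$, $o$ and $o'$, the two entry points are independent off $\mathcal A_{\nu+1}$. Each is either the starting vertex itself or has its law bounded by (21). (If $t_{\nu+1}=1$, both are the starting vertices.)

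Use (23) at time $t_\nu$, together with $h_{t_{\nu+1}}\ge h_{t_\nu}$, $t_{\nu+1}\le Ct_\nu$ and $m\ge N^\delta$. Averaging over $o,o'$, the conditional probability that $\mathcal A_{\nu+1}$ fails and the entry points are given vertices $i,i'\notin S_\nu$ is at most $\psi(i)\psi(i')$, where
$$\psi(i):=N^{-\delta/4}i^{-1/2}\ \ge\ \frac1n+N^{o(1)}(mi)^{-1/2}.$$
Sum (16) over $l\ge0$ and use (13). On the events we have retained, $\mathcal A_\nu\setminus\mathcal A_{\nu+1}$ has probability at most
$$CL^3\int_1^n\psi^2\,du\le CL^4N^{-\delta/2}.$$
There are $O_\eta(L)$ stages, so the total is $o(1)$. ∎

### Proof of the Theorem

Given $\zeta\in(0,1)$, choose $\eta$ as in Lemma 9, then a large $b\ge\max\{b_0,1/\zeta\}$, and then $\delta<\zeta/(4b)$. Write $\pi=\pi_{t_{(\delta)}}$.

Suppose $o,o'\in S(1)$. By Lemma 10, w.h.p. their $F$-paths are disjoint until they reach $S(t_{(\delta)})$, which spans a subtree of $T$ by Lemma 8. Hence
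$$d_T(o,o')=D(o)-D(\pi(o))+D(o')-D(\pi(o'))+d_T(\pi(o),\pi(o')).$$
Lemmas 8 and 9 now give $|d_T(o,o')-2D_*|\le C\zeta L^4$ w.h.p.

On $\mathcal G$ we have $|S(1)|\ge cn$, and w.h.p. $S(1)$ is the largest component. The same estimate therefore holds for two uniform vertices of the largest component. Finally, $\mathbb P(\mathcal G^c)\le C\zeta+o(1)$, $\zeta$ is arbitrary, and
$$2D_*=\frac{L^4}{16a}\sim\frac{(3-\tau)^4}{32\pi^2\sigma^2}(\log n)^4 .$$
This proves the limit, and with it the lower bound on the diameter. The upper bound is (20), since $b\delta\le1$. ∎
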